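\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,citecolor=red]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{definition}
\newtheorem{problem}{Problem}

\newcommand{\cN}{\mathcal{N}}
\newcommand{\SN}{S^{*}_{\mathcal{N}}}

\begin{document}

\title[Subsequences of Walsh--Fourier partial sums]{Sharp Weak Type Estimates for Subsequences of Walsh--Fourier Partial Sums}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 42C10; Secondary 42B25}
\keywords{Walsh--Fourier series, almost everywhere convergence, maximal functions}

\begin{abstract}
Let $\cN$ be an infinite set of natural numbers. We show that the Walsh--Fourier partial sums $S_nf$ converge almost everywhere along $\cN$ for every integrable $f$ if and only if there is an $L$ with the following property: for each $m$, the members of $\cN$ whose lowest $m$ binary digits change value at least $L$ times yield at most $L$ values of $\lfloor n/2^m\rfloor$. This solves a problem posed by Konyagin in his 2006 ICM address. If the condition fails, then almost everywhere divergence occurs in $\phi(L)$ whenever $\phi(t)=o(t\log\log t)$, and this cannot be improved in general. We also show that for a large class of lacunary sets, including the powers of $3$, the optimal Orlicz class is
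$$L\log\log L\,\log\log\log\log L\;.$$
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the almost everywhere convergence of Walsh--Fourier series along a prescribed set of indices. Let $r_0$ be the $1$-periodic function equal to $1$ on $[0,\frac12)$ and to $-1$ on $[\frac12,1)$, and let $r_j(x)=r_0(2^jx)$. For an integer $n\ge0$ with binary expansion $n=\sum_{j\ge0}\varepsilon_j(n)2^j$, the \emph{Walsh function} $w_n$ and the partial sum of a real function $f\in L^1[0,1)$ are
$$w_n=\prod_{j\ge0}r_j^{\varepsilon_j(n)}\;,\qquad S_nf=\sum_{l=0}^{n-1}\Big(\int_0^1fw_l\Big)w_l\;.$$
To an infinite set $\cN\subset\mathbb N$ we attach the maximal operator
$$\SN f(x)=\sup_{n\in\cN}|S_nf(x)|\;.$$
By the Walsh analogue of Carleson's theorem, due to Billard \cite{billard} and Sj\"olin \cite{sjolin}, there is an absolute constant $C$ such that
\begin{equation}\label{carleson}
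\|\SN f\|_2\le C\|f\|_2\;.
\end{equation}
On the other hand, Stein \cite{stein} showed that the Walsh--Fourier series of an integrable function may diverge almost everywhere.

One may hope to restore convergence in $L^1$ by passing to a subsequence. For the trigonometric system this never works, as Gosselin \cite{gosselin} proved. For the Walsh system it sometimes does, since $S_{2^k}f$ is a martingale. Konyagin \cite{konyaginicm} accordingly posed the following.

\begin{problem}[Konyagin]\label{pr}
Characterize the infinite sets $\cN$ such that $S_nf\to f$ almost everywhere along $\cN$ for every $f\in L^1[0,1)$.
\end{problem}

Call $j\ge0$ a \emph{jump} of $n$ if $\varepsilon_j(n)\ne\varepsilon_{j-1}(n)$, where $\varepsilon_{-1}(n)=0$. It is classical that $\cN$ has the property in Problem \ref{pr} if its members have a bounded number of jumps. Konyagin \cite{konyagin93} showed that this is not necessary.

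\begin{prop}\label{prop1}
Suppose that, for each $k$, every nonzero binary digit of $n_{k+1}$ lies above every nonzero binary digit of $n_k$. Then $S_{n_k}f\to f$ almost everywhere for every $f\in L^1[0,1)$.
\end{prop}

In the opposite direction, Goginava and Oniani \cite{go} proved the following.

\begin{prop}\label{prop2}
Suppose that each $n_{k+1}$ is obtained from $n_k$ by appending higher binary digits, and that the number of jumps of $n_k$ is unbounded. If $\phi$ is increasing and $\phi(t)=o(t\log\log t)$, then there is an $f\in\phi(L)$ such that $S_{n_k}f$ diverges everywhere.
\end{prop}

To our knowledge, these are the closest earlier results on Problem \ref{pr}. Each treats one particular arrangement of the digits.

A second line of work asks how close to $L^1$ one can come when $\cN=\{n_k\}$ is \emph{lacunary}, that is, when $\inf_k n_{k+1}/n_k>1$. For the trigonometric system, Konyagin \cite{konyaginicm} conjectured that the answer is $L\log\log L$, and Do and Lacey \cite{dolacey} took up the Walsh form of this conjecture. Improving their result, Di Plinio \cite{diplinio} obtained the following.

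\begin{prop}\label{prop3}
If $\cN$ is lacunary, then $S_nf\to f$ almost everywhere along $\cN$ for every $f\in L\log\log L\log\log\log\log L$.
\end{prop}

Lie \cite{lie} showed that the quadruple logarithm is needed for the trigonometric system. For the Walsh system the answer has to depend on the digits of the members of $\cN$, as the powers of $2$ show.

Our main result solves Problem \ref{pr}. For $m\ge0$ and $L\ge1$, let
$$\mathcal H_{m,L}=\big\{\lfloor n/2^m\rfloor:\ n\in\cN\text{ has at least $L$ jumps less than }m\big\}\;.$$
We call $\cN$ \emph{narrow} if there is an $L$ such that $\#\mathcal H_{m,L}\le L$ for every $m$.

\begin{thm}\label{t1}
Let $\cN$ be an infinite set of natural numbers.

If $\cN$ is narrow, then $\SN$ satisfies the weak type estimate
\begin{equation}\label{weak11}
|\{x\in[0,1):\SN f(x)>\alpha\}|\le CL^2\int_0^1\frac{|f|}{\alpha}\;,
\end{equation}
and $S_nf\to f$ almost everywhere along $\cN$ for every $f\in L^1[0,1)$.

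If $\cN$ is not narrow, then for every convex increasing function $\phi:[0,\infty)\to[0,\infty)$ with
$$\lim_{t\to\infty}\frac{\phi(t)}{t\log\log t}=0$$
there is an $f\in L^1[0,1)$ such that $\int_0^1\phi(|f|)<\infty$ and $\SN f=\infty$ almost everywhere.
\end{thm}

The sets in Proposition \ref{prop1} are narrow with $L=2$, and those in Proposition \ref{prop2} are not narrow.

Our second result shows that the gap between $L^1$ and $L\log\log L$ in Theorem \ref{t1} is exact, and that Proposition \ref{prop3} is sharp. A string $\xi=(\xi_j)_{j\ge0}$ of zeros and ones is a \emph{$2$-adic limit point} of $\cN$ if, for every $m$, infinitely many $n\in\cN$ satisfy $\varepsilon_j(n)=\xi_j$ for all $j<m$.

\begin{thm}\label{t2}
\textup{(i)} The lacunary set
$$\cN=\Big\{2^{4k^2}+2^{k^2}\,\frac{4^k-1}{3}:\ k\ge1\Big\}$$
is not narrow, but satisfies
\begin{equation}\label{weakll}
|\{x\in[0,1):\SN f(x)>\alpha\}|\le C\int_0^1\frac{|f|}{\alpha}\log\log\Big(e^e+\frac{|f|}{\alpha}\Big)\;.
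\end{equation}
Hence $S_nf\to f$ almost everywhere along $\cN$ for every $f\in L\log\log L$.

\textup{(ii)} Suppose that $\cN$ has a $2$-adic limit point that is not eventually constant. Then for every convex increasing function $\phi:[0,\infty)\to[0,\infty)$ with
$$\lim_{t\to\infty}\frac{\phi(t)}{t\log\log t\,\log\log\log\log t}=0$$
there is an $f\in L^1[0,1)$ such that $\int_0^1\phi(|f|)<\infty$ and $\SN f=\infty$ almost everywhere.
\end{thm}

Part (ii) applies to every set in Proposition \ref{prop2}. It also applies to the powers of $3$, whose $2$-adic closure is uncountable. Thus the Walsh form of the $L\log\log L$ conjecture is false, and Proposition \ref{prop3} gives the optimal Orlicz class for every lacunary set covered by (ii). We do not determine the optimal class for all of the remaining lacunary sets.

Both divergence results rest on \emph{crystallization}, which originates with Stokolos \cite{stokolos} and which we take from the work of Dmitrishin, Hagelstein, and Stokolos \cite{dhs} on rare bases of rectangles. The idea is to replace a small interval by a set on which only finitely many selected Rademacher functions are prescribed. The measure of such a crystal depends on the number of selected scales and not on the gaps between them. Here the scales are the jumps of $n$. As a result, an index with $q$ jumps, wherever they lie, produces a partial sum of size about $q$ on a set of measure about $2^{-q}$.

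We combine the crystals through Riesz products, a standard device in divergence theorems for Walsh series. The idea of adding functions of many different heights to gain a quadruple logarithm is due to Lie \cite{lie}. The positive results use a Walsh version of the multi-frequency Calder\'on--Zygmund decomposition of Nazarov, Oberlin, and Thiele \cite{not} and, as in \cite{dolacey,diplinio}, Khinchin's inequality together with a splitting of $f$ by height.

\section{Crystallization and Preliminary Estimates}

In this section we construct the crystals and explain how they lead to divergence. The letter $C$ denotes absolute constants, and integrals are over $[0,1)$ unless indicated otherwise.

Let $E_j$ be the operator that averages over the dyadic intervals of length $2^{-j}$. Equivalently, $E_j$ is the conditional expectation given $r_0,\dots,r_{j-1}$. Put
$$\Delta_j=E_{j+1}-E_j\;,\qquad Mf=\sup_{j\ge0}E_j|f|\;,\qquad T_n=\sum_{j\ge0}\varepsilon_j(n)\Delta_j\;.$$
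We have $l<n$ exactly when the highest digit in which $l$ and $n$ differ equals $1$ in $n$. This and a summation by parts give
\begin{equation}\label{paley}
w_nS_nf=T_n(w_nf)=\sum_{j\ge0}\big(\varepsilon_{j-1}(n)-\varepsilon_j(n)\big)E_j(w_nf)\;.
\end{equation}
Only the jumps of $n$ contribute to the last sum. Each $T_n$ is a martingale transform, so Burkholder's inequalities \cite{burkholder66,burkholder84} give
\begin{equation}\label{burk}
|\{|T_nh|>\alpha\}|\le\frac C\alpha\|h\|_1\;,\qquad \|T_nh\|_q\le q\|h\|_q\quad(2\le q<\infty)\;.
\end{equation}

Let $A=\{j_1<\dots<j_q\}$ be a set of nonnegative integers, with $q$ even, and let $\sigma\in\{-1,1\}^q$. Define $Y_0=[0,1)$ and
$$Y_s=\{x\in[0,1):r_{j_1}(x)=\sigma_1,\ \dots,\ r_{j_s}(x)=\sigma_s\}\qquad(1\le s\le q)\;.$$
We call $Y_{A,\sigma}=Y_q$ the \emph{crystal} associated to $A$ and $\sigma$. For fixed $A$, the $2^q$ crystals partition $[0,1)$. We also define
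$$u_{A,\sigma}=\sum_{s=1}^q(-1)^s\chi_{Y_{s-1}\setminus Y_s}-\frac13\chi_{Y_q}\;.$$

Since $Y_s$ fills half of $Y_{s-1}$, a downward induction shows that the average of $u_{A,\sigma}$ over $Y_s$ is $(-1)^{s+1}/3$ for $0\le s\le q$. The function $u_{A,\sigma}$ depends only on the $r_j$ with $j\in A$. Hence $\Delta_ju_{A,\sigma}=0$ for $j\notin A$, while
$$\Delta_{j_s}u_{A,\sigma}=\frac23(-1)^{s+1}\quad\text{on }Y_{A,\sigma}\;.$$
Say that $A$ \emph{alternates} for $n$ if $\varepsilon_{j_s}(n)$ is $1$ for odd $s$ and $0$ for even $s$. For example, the first $q$ jumps of $n$ form such a set. In this case $T_n$ retains exactly the $q/2$ positive differences, and we have proved the following.

\begin{lem}\label{l1}
The function $u_{A,\sigma}$ is bounded by $1$ in absolute value, has mean $-1/3$, and equals $-1/3$ on $Y_{A,\sigma}$. If $A$ alternates for $n$, then
$$T_nu_{A,\sigma}=\frac q3\quad\text{on }Y_{A,\sigma}\;.$$
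\end{lem}

We next place many such functions in a single function without increasing its $L^1$ norm. Call a finite family of integers $n(\ell)$ \emph{independent above $m$} if the digit strings of the numbers $\lfloor n(\ell)/2^m\rfloor$ are linearly independent over the field with two elements. Any set of integers giving more than $2^N$ values of $\lfloor n/2^m\rfloor$ contains such a family with $N$ members. For such a family, $E_m$ annihilates every nonempty product of distinct $w_{n(\ell)}$.

Suppose that $a\ge0$ and $-1\le\gamma_\ell\le1$ are functions of $r_0,\dots,r_{m-1}$, and form the Riesz product
$$f=a\prod_\ell\big(1+w_{n(\ell)}\gamma_\ell\big)\;.$$
This is a nonnegative Walsh polynomial. Expanding the product, we obtain
\begin{equation}\label{riesz}
E_mf=a\;,\qquad E_m(w_{n(\ell)}f)=a\gamma_\ell\;.
\end{equation}
The scales beyond $m$ do no harm, by the following lemma.

\begin{lem}\label{l2}
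Let $f\ge0$ satisfy $E_mf\le1$, and let $\lambda>0$. Let $G$ be the set on which $T_nE_m(w_nf)\ge2\lambda$ for at least one $n\in\cN$. Then
$$|\{x\in G:\SN f(x)<\lambda\}|\le C/\lambda\;.$$
\end{lem}

\begin{proof}
The set $G$ is a union of dyadic intervals $I$ of length $2^{-m}$, on each of which a single $n$ may be used. On $I$, \eqref{paley} gives
$$w_nS_nf=T_nE_m(w_nf)+\sum_{j\ge m}\varepsilon_j(n)\Delta_j(w_nf\chi_I)\;.$$
By \eqref{burk}, the last sum exceeds $\lambda$ in absolute value on a set of measure at most $C\lambda^{-1}\int_If\le C|I|/\lambda$. Now sum over $I$.
\end{proof}

Finally, we record a standard way to pass from polynomials to a divergent series.

\begin{lem}\label{l3}
Let $\phi$ be convex and increasing, with $\phi(0)=0$. Suppose that for every $\delta>0$ there are a number $\lambda\ge1/\delta$ and a Walsh polynomial $f\ge0$ such that
$$\int f\le1\;,\qquad\int\phi(f)\le\delta\lambda\;,\qquad|\{\SN f<\lambda\}|\le\delta\;.$$
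Then there is an $F\in L^1[0,1)$ such that $\int\phi(|F|)<\infty$ and $\SN F=\infty$ almost everywhere.
\end{lem}

\begin{proof}
For $k\ge1$ let $f_k$ and $\lambda_k$ correspond to $\delta=4^{-k}$, and put $c_k=k/\lambda_k$. Then $\sum c_k\le1$. Let $F=\sum_k\eta_kc_kf_k$, where the $\eta_k$ are independent random signs. The series converges in $L^1$, and by convexity
$$\int\phi(|F|)\le\sum_kc_k\int\phi(f_k)\le\sum_kk4^{-k}<\infty\;.$$

By the Borel--Cantelli lemma, almost every $x$ satisfies $c_k\SN f_k(x)\ge k$ for all large $k$. Fix such $x$ and $k$. Whatever the other signs are, the triangle inequality shows that at least one value of $\eta_k$ gives $\SN F(x)\ge k$. Letting $k\to\infty$, we see that $\SN F(x)=\infty$ with probability at least $1/2$. This is a tail event, because each $\SN f_k$ is bounded, so its probability is $1$. Fubini's theorem now provides a suitable choice of signs.
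\end{proof}

Subtracting a constant from $\phi$ does not affect either theorem, so from now on we assume that $\phi(0)=0$. In particular, $\phi(t)/t$ is nondecreasing.

\section{Proof of Theorem \ref{t1}}

\begin{proof}[Proof of Theorem \ref{t1}]
Suppose first that $\#\mathcal H_{m,L}\le L$ for all $m$. In proving \eqref{weak11} we may assume that $\alpha\ge\|f\|_1$. The set $\Omega=\{Mf>\alpha\}$ has measure at most $\|f\|_1/\alpha$. It is the disjoint union of the maximal dyadic intervals $I$ on which the average of $|f|$ exceeds $\alpha$, and each of these averages is at most $2\alpha$.

For such an interval $I$, of length $2^{-m}$, put
$$g_I=\chi_I\sum_{t\in\mathcal H_{m,L}}\Big(\frac1{|I|}\int_Ifw_{2^mt}\Big)w_{2^mt}\;,\qquad b_I=f\chi_I-g_I\;.$$
The functions $w_{2^mt}$ are orthogonal on $I$. Moreover, if $t=\lfloor n/2^m\rfloor$, then $w_n$ is a constant multiple of $w_{2^mt}$ on $I$. Therefore
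\begin{equation}\label{cancel}
\int w_nb_I=0\quad\text{if $n\in\cN$ has at least $L$ jumps less than $m$.}
\end{equation}
Let $b=\sum_Ib_I$ and $g=f-b$. Then $|g|\le2L\alpha$ almost everywhere, $\|g\|_1\le L\|f\|_1$, and $\|b\|_1\le2L\|f\|_1$. By \eqref{carleson},
$$|\{\SN g>\alpha/2\}|\le C\alpha^{-2}\|g\|_2^2\le CL^2\|f\|_1/\alpha\;.$$

Now let $x\notin\Omega$ and $n\in\cN$, and let $j$ be a jump of $n$ other than its first $L-1$ jumps. Let $I'$ be the dyadic interval of length $2^{-j}$ that contains $x$. Every $I$ that meets $I'$ is strictly contained in $I'$, so it has length $2^{-m}$ with $m>j$. Thus \eqref{cancel} applies to it, and $E_j(w_nb)(x)=0$. Fewer than $L$ terms therefore survive in the last sum of \eqref{paley}, and
$$\SN b(x)\le L\,Mb(x)\qquad(x\notin\Omega)\;.$$
Since $|\{L\,Mb>\alpha/2\}|\le4L^2\|f\|_1/\alpha$, we obtain \eqref{weak11}. Almost everywhere convergence follows because the Walsh polynomials are dense in $L^1$.

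Suppose now that $\cN$ is not narrow. Let $q$ be a large even number, and put $N=q2^q$ and $L=2^N$. There is an $m$ with $\#\mathcal H_{m,L}>2^N$. Hence we can choose $n(1),\dots,n(N)\in\cN$ that are independent above $m$ and have at least $q$ jumps less than $m$ each. Let $A_\ell$ consist of the first $q$ jumps of $n(\ell)$.

The $2^q$ crystals associated to $A_\ell$ partition $[0,1)$. We may therefore choose $\sigma(1),\dots,\sigma(N)$ in turn so that $Y_{A_\ell,\sigma(\ell)}$ covers at least the fraction $2^{-q}$ of the set left uncovered by its predecessors. The union of these $N$ crystals misses a set of measure at most $(1-2^{-q})^N\le e^{-q}$.

Define
$$f=\prod_{\ell=1}^N\big(1+w_{n(\ell)}u_{A_\ell,\sigma(\ell)}\big)\;.$$
By \eqref{riesz} and Lemma \ref{l1}, we have $E_mf=1$ and
$$T_{n(\ell)}E_m(w_{n(\ell)}f)=\frac q3\quad\text{on }Y_{A_\ell,\sigma(\ell)}\;.$$
Lemma \ref{l2} then gives
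$$|\{\SN f<q/6\}|\le e^{-q}+C/q\;.$$
On the other hand, $0\le f\le2^N$, $\int f=1$, and $\log\log2^N\le Cq$. Hence
$$\int\phi(f)\le\frac{\phi(2^N)}{2^N}=o(q)\qquad(q\to\infty)\;.$$
Lemma \ref{l3}, with $\lambda=q/6$, completes the proof.
\end{proof}

\section{Proof of Theorem \ref{t2}}

\begin{proof}[Proof of Theorem \ref{t2}\,\textup{(i)}]
Write $n_k=2^{4k^2}+\nu_k$, where $\nu_k=2^{k^2}(4^k-1)/3$. The nonzero digits of $\nu_k$ are at the positions $k^2,k^2+2,\dots,k^2+2k-2$. With $m=4k^2$, the numbers $n_k,\dots,n_{2k-1}$ have at least $2k$ jumps less than $m$ and give $k$ different values of $\lfloor n/2^m\rfloor$. So $\cN$ is not narrow.

Let $H_i=\exp(\exp(2^i))$, and write $f=\sum_{i\ge1}f_i$, where
$$f_1=f\chi_{\{|f|\le H_1\}}\;,\qquad f_i=f\chi_{\{H_{i-1}<|f|\le H_i\}}\quad(i\ge2)\;.$$
The function $F=\sum_i2^i|f_i|$ is at most $C|f|\log\log(e^e+|f|)$. By scaling, \eqref{weakll} will follow from
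\begin{equation}\label{goal}
|\{\SN f>602\}|\le C\|F\|_1\;,
\end{equation}
and we may assume that $\|F\|_1\le1$.

Let $\tau(x)$ be the least $j$ with $E_jF(x)>1$, with $\tau(x)=\infty$ if there is none. Then $|\{\tau<\infty\}|\le\|F\|_1$, and the stopped martingale satisfies $E_{\tau\wedge j}F\le2$ for all $j$. Put
$$g_{k,i}=E_{\tau\wedge(k+1)^2}(w_{n_k}f_i)\;,\qquad p_{k,i}=E_{\tau\wedge k^2}|f_i|\;,\qquad\beta_{k,i}=p_{k,i}+4^{-i}\;.$$
We have
\begin{equation}\label{sizes}
|g_{k,i}|\le p_{k+1,i}\le2^{1-i}\;,\qquad\sum_i2^i\beta_{k,i}\le3\;.
\end{equation}
The operator $T_{\nu_k}$ involves only the $E_j$ with $k^2\le j\le(k+1)^2$. Also $T_{n_k}=\Delta_{4k^2}+T_{\nu_k}$, and $|\Delta_jh|\le E_j|h|$ for every $h$. Hence \eqref{paley} gives
\begin{equation}\label{split}
|S_{n_k}f|\le1+\Big|\sum_iT_{\nu_k}g_{k,i}\Big|\quad\text{on }\{\tau=\infty\}\;.
\end{equation}

We claim that
\begin{equation}\label{square}
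\sum_k\|g_{k,i}\|_2^2\le Ce^{2^i}\|f_i\|_1\;.
\end{equation}
Since $(k+1)^2\le4k^2$, Jensen's inequality allows us to replace $g_{k,i}$ here by $G_k=E_{\tau\wedge4k^2}(w_{n_k}f_i)$. On $\{\tau>4k^2\}$ we have $|G_k|=|\Delta_{4k^2}f_i|$. The functions $\chi_{\{\tau>j\}}\Delta_jf_i$ are the differences of the martingale $E_{\tau\wedge j}f_i$, which is bounded by $1$. So these sets contribute at most $\|f_i\|_1$ in total.

It remains to consider a dyadic interval $I$ of length $2^{-j}$ on which $\tau=j$, and those $k$ with $4k^2\ge j$. For these $k$, the value of $G_k$ on $I$ is the average of $w_{n_k}f_i$ over $I$, and the functions $w_{n_k}$ are independent random signs on $I$. Let $s=\log H_i=e^{2^i}$ and let $s'$ be the conjugate exponent. The dual form of Khinchin's inequality gives, on $I$,
\begin{align*}
\sum_{4k^2\ge j}|G_k|^2&\le Cs\Big(\frac1{|I|}\int_I|f_i|^{s'}\Big)^{2/s'}\\
&\le CsH_i^{2/s}\Big(\frac1{|I|}\int_I|f_i|\Big)^{2/s'}\le\frac{Cs}{|I|}\int_I|f_i|\;.
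\end{align*}
The last step uses that $s'\le2$ and that the average of $|f_i|$ over $I$ is at most $1$. Integrating over $I$ and summing proves \eqref{square}.

Now write $g_{k,i}=g'_{k,i}+g''_{k,i}$, where $g''_{k,i}$ is the restriction of $g_{k,i}$ to the set $\{p_{k+1,i}>2\beta_{k,i}\}$. On this set,
$$|g_{k,i}|\le p_{k+1,i}\le2(p_{k+1,i}-p_{k,i})\le4^i(p_{k+1,i}-p_{k,i})^2\;.$$
For fixed $i$, the sequence $p_{k,i}$ is a nonnegative martingale bounded by $2^{1-i}$, with mean $\|f_i\|_1$. Orthogonality of its differences gives
$$\sum_k\|g''_{k,i}\|_1\le4^i\cdot2^{1-i}\|f_i\|_1=2^{i+1}\|f_i\|_1\;.$$
By the first inequality in \eqref{burk},
\begin{equation}\label{bad1}
\sum_k\Big|\Big\{\Big|T_{\nu_k}\sum_ig''_{k,i}\Big|>1\Big\}\Big|\le C\|F\|_1\;.
\end{equation}

Next, $|g'_{k,i}|\le2\beta_{k,i}$. The function $\beta_{k,i}$ is constant on dyadic intervals of length $2^{-k^2}$, so multiplication by it commutes with $T_{\nu_k}$. The second inequality in \eqref{burk}, with $q=2^i$, yields
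$$|\{|T_{\nu_k}g'_{k,i}|>200\cdot2^i\beta_{k,i}\}|\le100^{-q}\int\Big|\frac{g'_{k,i}}{2\beta_{k,i}}\Big|^q\le100^{-q}\,16^i\,\|g_{k,i}\|_2^2\;.$$
Since $16^i\le4^q$ and $4e<100$, it follows from \eqref{square} that
\begin{equation}\label{bad2}
\sum_{i}\sum_k|\{|T_{\nu_k}g'_{k,i}|>200\cdot2^i\beta_{k,i}\}|\le C\|f\|_1\le C\|F\|_1\;.
\end{equation}
Outside $\{\tau<\infty\}$ and the sets in \eqref{bad1} and \eqref{bad2}, the estimates \eqref{sizes} and \eqref{split} give $|S_{n_k}f|\le1+1+600$ for every $k$. This proves \eqref{goal}. Convergence follows because the Walsh polynomials are dense in $L\log\log L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}\,\textup{(ii)}]
Let $\xi$ be the limit point. Let $J$ be a large integer and put $K=2^J$. Throughout the proof, the index $i$ runs over $K<i\le2K$. We use one layer of crystals for each $i$.

For each $i$ choose sets $A_{i,h}$ of positions and single positions $z_{i,h}$, arranged in the order
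$$A_{i,0}<z_{i,1}<A_{i,1}<z_{i,2}<\dots<z_{i,J}<A_{i,J}\;.$$
We require that each $A_{i,h}$ have $2^i$ elements, at which the digits of $\xi$ read $1,0,1,0,\dots$. We also require that all positions of layer $i+1$ precede all positions of layer $i$. This is possible because $\xi$ is not eventually constant. Let $m$ exceed all of these positions.

Let $h_i(x)$ be the largest $h\in\{0,\dots,J\}$ such that $r_{z_{i,s}}(x)=1$ for all $1\le s\le h$, and put
$$a_i=2^{J-i}\chi_{\{h_i=J\}}\;.$$
Then $\int a_i=2^{-i}$ and $\sum_ia_i\le2^{J-K}\le1$.

A \emph{label} $\ell$ is a choice, for every $i$, of a number $h\in\{0,\dots,J\}$ and a sign vector $\sigma\in\{-1,1\}^{2^i}$. We write $Y_{\ell,i}$ and $u_{\ell,i}$ for the corresponding $Y_{A_{i,h},\sigma}$ and $u_{A_{i,h},\sigma}$. Infinitely many members of $\cN$ share their lowest $m$ digits with $\xi$. Among them we choose integers $n(\ell)$, one for each label, that are independent above $m$. Define
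$$\gamma_{\ell,i}=u_{\ell,i}\prod_{i'>i}\chi_{Y_{\ell,i'}}\;,\qquad f_i=a_i\prod_\ell\big(1+w_{n(\ell)}\gamma_{\ell,i}\big)\;,\qquad f=\sum_if_i\;.$$
By \eqref{riesz}, we have $\int f_i=2^{-i}$, $E_mf\le1$, and
\begin{equation}\label{layers}
E_m(w_{n(\ell)}f)=\sum_ia_i\gamma_{\ell,i}\;.
\end{equation}

We first estimate $\int\phi(f)$. If $\gamma_{\ell,i}(x)\ne0$, then the sign vectors of $\ell$ in the layers $i'>i$ are determined by $x$ and by the numbers $h$ of $\ell$. So for each $x$ the number of such labels is at most
$$(J+1)^K\prod_{i'\le i}2^{2^{i'}}\le2^{3\cdot2^i}\;.$$
Consequently $Kf_i\le B_i$, where $B_i=K2^{2^{3\cdot2^i}}$. We have $\log\log B_i\le C2^i$ and $\log\log\log\log B_i\le CJ$. By convexity and the hypothesis on $\phi$,
\begin{equation}\label{cost}
\int\phi(f)\le\frac1K\sum_i\int\phi(Kf_i)\le\sum_i\frac{\phi(B_i)}{B_i}\,2^{-i}=o(KJ)\qquad(J\to\infty)\;.
\end{equation}

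We now bound the partial sums from below. Given $x$, let $\ell$ be the label that in each layer has $h=h_i(x)$ and $x\in Y_{\ell,i}$. We claim that
\begin{equation}\label{gain}
T_{n(\ell)}(a_i\gamma_{\ell,i})(x)\ge\frac16\,2^{h_i(x)}\;.
\end{equation}
Fix $i$, and write $h=h_i(x)$ and $A=A_{i,h}$. The three factors of $a_i\gamma_{\ell,i}$ depend on disjoint sets of Rademacher functions, so
$$e_j:=E_j(a_i\gamma_{\ell,i})(x)=E_ja_i(x)\cdot E_ju_{\ell,i}(x)\cdot E_j\Big(\prod_{i'>i}\chi_{Y_{\ell,i'}}\Big)(x)\;.$$
The left side of \eqref{gain} is $\sum_{j<m}\xi_j(e_{j+1}-e_j)$, and we split this sum into three ranges.

As $j$ increases from $0$ to $\min A$, the middle factor stays equal to $-1/3$, while the other two are nonnegative and increase to $2^{h-i}$ and $1$. So the terms with $j<\min A$ contribute at most $2^{h-i}/3$ in absolute value.

For $\min A\le j\le\max A+1$ the two outer factors are constant. By Lemma \ref{l1}, the terms with $\min A\le j\le\max A$ contribute exactly $2^{h-i}\cdot2^i/3=2^h/3$.

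Finally, $e_{\max A+1}=-2^{h-i}/3$. If $h=J$, then $e_j$ does not change again. If $h<J$, it changes once, to $0$, when $j$ passes $z_{i,h+1}$. So the terms with $j>\max A$ also contribute at most $2^{h-i}/3$ in absolute value. Since $i\ge2$, this proves \eqref{gain}.

The functions $h_i$ are independent. Each takes the value $h<J$ on a set of measure $2^{-h-1}$ and the value $J$ on a set of measure $2^{-J}$. Hence $\int2^{h_i}\ge J/2$ and $\int4^{h_i}\le2K$, so $\sum_i2^{h_i}$ has mean at least $KJ/2$ and variance at most $2K^2$. By Chebyshev's inequality, it is at least $KJ/4$ outside a set of measure $32/J^2$. Combining this with \eqref{layers}, \eqref{gain}, and Lemma \ref{l2}, we obtain
$$\Big|\Big\{\SN f<\frac{KJ}{48}\Big\}\Big|\le\frac{32}{J^2}+\frac C{KJ}\;.$$
In view of \eqref{cost}, Lemma \ref{l3} applies with $\lambda=KJ/48$ and completes the proof.
\end{proof}

\end{document}
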